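\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\calO}{\mathcal{O}}
\newcommand{\bk}{\bar{k}}
\newcommand{\bX}{\bar{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}
\title[Quasi-$K3$ and quasi-Enriques fibrations]{The characteristics of quasi-$K3$ and quasi-Enriques fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Quasi-elliptic fibrations exist only in characteristics $2$ and $3$. We prove the corresponding theorem for fibrations in surfaces. A regular projective surface with numerically trivial canonical class over any field of characteristic $p$ is geometrically normal if $p\geq 13$, and smooth if $p\geq 23$. Both bounds are optimal. Non-smooth surfaces with trivial, finite non-trivial, or infinite geometric fundamental group exist exactly for $p\leq 19$, $p\leq 7$, or $p\leq 3$, respectively.
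\end{abstract}

\maketitle

{\bf Contents}
\begin{itemize}
\item[\S \ref{intro}] Introduction \hfill \pageref{intro}
\item[\S \ref{prelim}] Preliminaries \hfill \pageref{prelim}
\item[\S \ref{isolated}] Isolated singularities \hfill \pageref{isolated}
\item[\S \ref{resolution}] The minimal resolution \hfill \pageref{resolution}
\item[\S \ref{configurations}] Possible configurations of curves \hfill \pageref{configurations}
\item[\S \ref{bounds}] Bounds for the characteristic \hfill \pageref{bounds}
\item[\S \ref{examples}] Construction of non-smooth surfaces \hfill \pageref{examples}
\item[\S \ref{eleven}] A non-normal surface in characteristic $11$ \hfill \pageref{eleven}
\end{itemize}

\section{Introduction}\label{intro}

Let $k$ be a field of characteristic $p>0$, not necessarily perfect, with algebraic closure $\bk$. By a \emph{regular surface} we mean a regular projective surface $X$ over $k$ with ${\rm H}^0(X,\calO_X)=k$, and we write $\bX=X\otimes_k\bk$. This paper determines the characteristics in which a regular surface with numerically trivial canonical class can fail to be smooth.

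The question comes from the study of fibrations. The generic fiber of a fibration on a smooth variety is regular, but the general fibers may all be singular, non-normal or even non-reduced. For curves this is controlled by a classical result.

\begin{theorem}{\rm (Tate \cite{T})}
A regular, geometrically integral projective curve of arithmetic genus $g$ is smooth if $p>2g+1$.
\end{theorem}

For $g=1$ the exceptions are the quasi-elliptic fibrations in characteristics $2$ and $3$, studied by Bombieri and Mumford \cite{BM}. They account for much of what is special about surfaces in these characteristics. For instance, in the classification of Enriques surfaces with finite automorphism group by Katsura, Kond\=o and Martin \cite{KKM}, every type without a complex counterpart carries such a fibration.

In the classification of threefolds one needs the same information for two kinds of fibers: del Pezzo surfaces, which occur in Mori fiber spaces, and surfaces with $K_X\equiv 0$, which occur in Iitaka fibrations. The first kind is understood.

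\begin{theorem}{\rm (Patakfalvi and Waldron \cite{PW}, Bernasconi and Tanaka \cite{BT})}\label{dP}
A regular del Pezzo surface is geometrically normal if $p\geq 5$, and smooth if $p\geq 11$.
\end{theorem}

For the second kind there is no ample anticanonical class to work with, and the answer is different. Wang and Zhang \cite{WZ} recently constructed geometrically non-normal examples in characteristics $p\leq 7$, and Chen, Wang and Zhang \cite{CWZ} studied effective non-vanishing for these surfaces. On the local side, Hirokado \cite{H} and Schr\"oer \cite{S} investigated the singularities that can appear on a geometric generic fiber.

To state our results, we divide regular surfaces with $K_X\equiv 0$ into three classes by the \'etale fundamental group $\pi_1(\bX)$. For smooth surfaces with $p\neq 2$, this group is trivial for $K3$ surfaces, finite and non-trivial for Enriques surfaces, and infinite for the remaining ones. Accordingly, we call a non-smooth surface of the first class \emph{quasi-$K3$} and one of the second class \emph{quasi-Enriques}.

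\begin{theorem}\label{mainNormal}
Let $X$ be a regular surface with $K_X\equiv 0$.
\begin{enumerate}[label={\rm(\Alph*)}]
\item Assume that $p\geq 13$, or that $p\geq 5$ and $\pi_1(\bX)\neq 1$. Then $\bX$ is normal and has at most rational double points.
\item Neither bound can be lowered. There are geometrically non-normal examples with $p=11$, and with $p=3$ and $\pi_1(\bX)\neq 1$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{mainSmooth}
Let $X$ be a regular surface with $K_X\equiv 0$.
\begin{enumerate}[label={\rm(\Alph*)}]
\item If $X$ is not smooth, then the class of $X$ and the characteristic form an entry marked $\bigcirc$ in Table {\rm\ref{mainTable}}. If moreover $p\geq 13$, then $\bX$ has exactly one singular point, of type $A_{p-1}$, and its minimal resolution is a $K3$ surface.
\item Every entry marked $\bigcirc$ is realized by a non-smooth regular surface over a suitable field.
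\end{enumerate}
\end{theorem}

\begin{table}[!htb]
\centering
\begin{tabular}{|c|c|c|c|c|c|c|c|c|c|}
\hline
$\pi_1(\bX)$ & $p=2$ & $3$ & $5$ & $7$ & $11$ & $13$ & $17$ & $19$ & $\geq 23$\\ \hline
trivial & $\bigcirc$ & $\bigcirc$ & $\bigcirc$ & $\bigcirc$ & $\bigcirc$ & $\bigcirc$ & $\bigcirc$ & $\bigcirc$ & $\times$\\ \hline
finite, non-trivial & $\bigcirc$ & $\bigcirc$ & $\bigcirc$ & $\bigcirc$ & $\times$ & $\times$ & $\times$ & $\times$ & $\times$\\ \hline
infinite & $\bigcirc$ & $\bigcirc$ & $\times$ & $\times$ & $\times$ & $\times$ & $\times$ & $\times$ & $\times$\\ \hline
\end{tabular}
\medskip
\caption{}\label{mainTable}
\end{table}

No restriction is placed on the degree of imperfection of $k$, and $\bX$ is not assumed to be reduced. We also check that the conclusions of Theorem \ref{dP} hold whenever $-K_X$ is nef and not numerically trivial (Proposition \ref{nef}). Together these results cover all fibrations of relative dimension two that come out of the minimal model program for smooth varieties.

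\begin{corollary}\label{fibration}
Let $f:\mathcal{X}\to T$ be a projective morphism of varieties over an algebraically closed field of characteristic $p$, with $f_*\calO_{\mathcal X}=\calO_T$ and $\dim\mathcal X=\dim T+2$. Assume that $\mathcal X$ is regular in codimension $2$ and that $-K_{\mathcal X}$ is nef on the generic fiber. Then a general fiber of $f$ is normal if $p\geq 13$, and smooth if $p\geq 23$. Both bounds are optimal already for threefolds.
\end{corollary}

We do not classify the geometrically non-normal surfaces in characteristics $p\leq 11$, and we obtain nothing for fibers of dimension three or more.

The proof runs as follows. A $p$-basis of $k$ gives an absolute differential form on $X$. Its divisor of zeros $B$ measures the failure of geometric normality. It plays the role that the conductrix of Ekedahl and Shepherd-Barron \cite{ES} plays for Enriques surfaces, and the plan of constraining it through configurations of $(-2)$-curves is modelled on \cite{ES} and \cite{KKM}.

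Suppose that $\bX$ has singularities worse than rational double points, and that $p\geq 5$. The base change formula of Tanaka \cite{Ta}, Patakfalvi and Waldron \cite{PW}, and Ji and Waldron \cite{JW} then shows that a resolution $Z$ of $\bX_{\rm red}$ carries an anticanonical divisor, in which the curves above $B$ have multiplicity at least $p-1$. For $p\geq 13$ this forces $B$ to be negative definite (Theorem \ref{negative}). This is the main step, and the number $13$ comes from the multiplicities of a fiber of type ${\rm II}^*$. After contracting $B$, only isolated singularities remain, and a lower bound for their geometric genus finishes the argument (Proposition \ref{local}). The examples are constructed in Sections \ref{examples} and \ref{eleven}.

\section{Preliminaries}\label{prelim}

A regular surface descends to a regular surface over a finitely generated subfield of $k$, and it stays regular over the separable closure of that subfield. These operations do not affect the statements we have to prove. So, from here to the end of Section \ref{bounds}, we assume that \emph{$k$ is separably closed and $[k:k^p]=p^r$ is finite}. In particular, finite extensions of $k$ have $p$-power degree. Intersection numbers on $X$ are computed over $k$.

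\subsection{Purely inseparable base change}

Let $F$ be the function field of $X$. The sheaf $\Omega_X=\Omega_{X/{\bf F}_p}$ is locally free of rank $r+2$. Fix a $p$-basis $t_1,\ldots,t_r$ of $k$, numbered so that $dt_1,\ldots,dt_s$ is a basis of the $F$-span of $dt_1,\ldots,dt_r$ in $\Omega_F$. We denote by $B$ the divisorial part of the zero scheme of
$$dt_1\wedge\cdots\wedge dt_s\in {\rm H}^0(X,\textstyle\bigwedge^s\Omega_X).$$
Let $Y$ be the normalization of $\bX_{\rm red}$. The projection $\pi:Y\to X$ is a universal homeomorphism, and every prime divisor on $Y$ has a $p$-power multiple which is the pullback of a prime divisor on $X$.

The following formula is essentially contained in \cite{Ta}, \cite{PW} and \cite{JW}. We include the proof because we need the comparison with $B$ as an inequality of divisors.

\begin{prop}\label{basechange}
There is an effective Weil divisor $C$ on $Y$ such that
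$$K_Y+(p-1)C\sim \pi^*K_X,\qquad pC\geq \pi^*B.$$
\end{prop}

\begin{proof}
Let $X_i$ be the normalization of $X$ in $Fk^{1/p^i}$, and let $\pi_1:X_1\to X$ be the projection. At a point of codimension one, the theorem of Kimura and Niitsuma \cite{KN} on $p$-bases gives
$$\calO_{X_1}=\calO_X[u_1,\ldots,u_s]/(u_1^p-a_1,\ldots,u_s^p-a_s),$$
where $a_1,\ldots,a_s$ are part of a $p$-basis of $\calO_X$. So $\Omega_{X_1/X}$ is locally free in codimension one. There we have the canonical bundle formula $\omega_{X_1/X}\cong(\det\Omega_{X_1/X})^{1-p}$ (see \cite{E}, \cite{PW}).

The roots $\tau_j=t_j^{1/p}$ are global functions on $X_1$. Let $C_1$ be the effective divisor of the section $d\tau_1\wedge\cdots\wedge d\tau_s$ of $\det\Omega_{X_1/X}$. Then $K_{X_1}+(p-1)C_1\sim\pi_1^*K_X$. Write $\tau_j=g_j(u)$ with $g_j$ a polynomial over $\calO_X$. Taking $p$-th powers and differentiating, we get $dt_j=\sum_i(\partial g_j/\partial u_i)^p\,da_i$. Hence $pC_1=\pi_1^*B$.

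The construction of $C_1$ uses only normality, so it applies to each $X_{i+1}\to X_i$. For large $i$ we have $Y=X_i\otimes_{k^{1/p^i}}\bk$. Let $C$ be the sum of the pullbacks of the divisors obtained in these steps.
\end{proof}

\begin{lemma}\label{reduced}
If $h^0(X,\calO_X(B))=1$, then $X$ is smooth outside $B$ and finitely many points.
\end{lemma}

\begin{proof}
The wedge products of $s$ of the forms $dt_j$ are all sections of the subsheaf $\calO_X(B)\subset\bigwedge^s\Omega_X$. So they are proportional over $k$. By Cramer's rule, every $dt_j$ is a $k$-linear combination of $dt_1,\ldots,dt_s$.

It follows that $k\subset F^p(t_1,\ldots,t_s)$, and that the derivations $\partial/\partial t_1,\ldots,\partial/\partial t_s$ of this field over $F^p$ preserve $k$. Their common kernel $k\cap F^p$ then has index at most $p^s$ in $k$. But $k$ is algebraically closed in $F$, so $k\cap F^p=k^p$. Thus $s=r$. Now $\Omega_{X/k}=\Omega_X/\langle dt_1,\ldots,dt_r\rangle$ is locally free of rank $2$ wherever $dt_1\wedge\cdots\wedge dt_r$ does not vanish.
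\end{proof}

\subsection{$(-2)$-curves}

In this subsection, $p\neq 2$ and $K_X\equiv 0$. Let $R$ be an integral curve on $X$ with $R^2<0$. Put $L={\rm H}^0(R,\calO_R)$ and $d(R)=[L:k]$. Since $\deg\omega_R=R^2<0$, we have ${\rm H}^1(R,\calO_R)=0$, so $R$ is an integral conic over $L$. As $L$ is separably closed and $p\neq2$,
$$R\cong {\bf P}^1_L,\qquad R^2=-2d(R).$$
We call $R$ a \emph{$(-2)$-curve}. The number $d(R)$ is a power of $p$, and it divides the intersection number of $R$ with any divisor.

\begin{lemma}\label{restriction}
Every $(-2)$-curve $R$ satisfies $B\cdot R\leq 2d(R)$.
\end{lemma}

\begin{proof}
On $R\cong{\bf P}^1_L$ we have the conormal sequence
$$0\to\calO(2)\to\Omega_X|_R\to\calO^{\oplus r}\oplus\calO(-2)\to 0.$$
Hence $\bigwedge^s\Omega_X|_R$ is filtered by line bundles of degree at most $2$ over $L$. The map $\calO_X(B)|_R\to\bigwedge^s\Omega_X|_R$ is non-zero by the definition of $B$.
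\end{proof}

\begin{lemma}\label{contraction}
A negative definite configuration of $(-2)$-curves can be contracted by a morphism $X\to X'$ to a normal projective surface. The surface $X'$ is a local complete intersection, and $K_X$ is the pullback of $K_{X'}$. If $d(R)>1$ for all contracted curves $R$, then the singular points of $X'$ have residue fields different from $k$.
\end{lemma}

\begin{proof}
Every non-zero effective cycle $\Theta$ on the configuration has $\chi(\calO_\Theta)=-\Theta^2/2>0$. By Lipman \cite[Theorem 27.1 and \S\S 23--24]{L}, the contraction exists and yields rational double points, which are hypersurface singularities. If $\Theta$ is the fundamental cycle over such a point, then the residue field is ${\rm H}^0(\calO_\Theta)$, and ${\rm H}^1(\calO_\Theta)=0$. So its degree is $-\Theta^2/2$, which is divisible by $p$ if all $d(R)$ are.
\end{proof}

\subsection{Curves on smooth surfaces}

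We recall two standard facts about a smooth projective surface $Z$ over $\bk$.

An effective, nef and big divisor $P$ is numerically $1$-connected. Hence $h^0(\calO_P)=1$, and
\begin{equation}\label{adjunction}
-K_Z\cdot P\leq P^2+2.
\end{equation}

Let $G$ be a connected effective divisor with coprime multiplicities, all of whose components are orthogonal to both $G$ and $K_Z$. Then $G$ is of one of Kodaira's types (see \cite[Chapter III]{CD}). So either $G$ is reduced with points of multiplicity at most $3$, or it has normal crossing support and multiplicities at most $6$. In both cases $(Z,\frac16G)$ is log canonical. That is, let $\nu:Z'\to Z$ be a birational morphism of smooth surfaces, and let a prime divisor on $Z'$ have multiplicity $m$ in $\nu^*G$ and $a$ in $K_{Z'}-\nu^*K_Z$. Then
\begin{equation}\label{lct}
m\leq 6(a+1).
\end{equation}

\section{Isolated singularities}\label{isolated}

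The geometric genus $p_g$ of a normal surface singularity over $\bk$ is the dimension of ${\rm H}^1(W,\calO_W)$, where $W$ is a resolution of its local ring. We first bound it from below, using an argument of Brian\c{c}on--Skoda type (compare \cite{LT}).

\begin{lemma}\label{genus}
Give the variables of $T=\bk[[x_1,\ldots,x_{c+2}]]$ positive integer weights $\alpha_i$, with $\alpha_1=1$. Let $R=T/(f_1,\ldots,f_c)$ be a normal surface singularity, and let $m\geq1$. Assume that $f_j$ has weighted order at least $d_j\geq m$, and that
$$\textstyle\sum d_j-\sum\alpha_i\geq m-1.$$
Then $p_g(R)\geq m$.
\end{lemma}

\begin{proof}
Let $\fb_j\subset T$ be the ideal generated by the monomials of weight at least $j$. Choose a common multiple $N\geq m$ of the weights. Choose $u,v\in\fb_N$ generating a reduction $Q$ of $\fb_NR$. The ideal $\fb_{2N}$ is integral over $\fb_N^2$, so $\fb_{2N}R$ lies in the integral closure $\overline{Q^2}$.

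Write $(u,v,f_1,\ldots,f_c)=(x_1^m,x_2,\ldots,x_{c+2})M$, by assigning each monomial on the left to one element on the right which divides it. The weighted order of $\det M$ is at least
$$\textstyle 2N+\sum d_j-\sum\alpha_i-(m-1)\geq 2N.$$
So $\det M\in\overline{Q^2}$. Both sequences are regular. Hence, by Northcott \cite{N}, $\det M$ generates a submodule of $R/Q$ isomorphic to $T/(x_1^m,x_2,\ldots,x_{c+2})$, which has length $m$. Therefore $\overline{Q^2}/Q\overline{Q}$ has length at least $m$.

Now take a resolution $W$ on which $Q\calO_W=\calO_W(-E)$ is invertible. The Koszul sequence
$$0\to\calO_W\to\calO_W(-E)^{\oplus2}\to\calO_W(-2E)\to0$$
embeds $\overline{Q^2}/Q\overline{Q}$ in ${\rm H}^1(W,\calO_W)$.
\end{proof}

For regular local rings, the part of the next proposition concerning rational double points is due to Schr\"oer \cite{S}.

\begin{prop}\label{local}
Assume $p\geq7$. Let $(A,\fm)$ be the local ring of a surface over $k$ at a closed point with residue field $\kappa\neq k$. Assume that $A$ is a complete intersection, and that $A\otimes_k\bk$ is normal and singular. Then one of the following holds for $A\otimes_k\bk$.
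\begin{enumerate}
\item[$(1)$] It is of type $A_n$ with $n\geq p-1$. If $A$ is regular, then $n+1=[\kappa:k]$.
\item[$(2)$] Its geometric genus is at least $\lfloor p/6\rfloor$.
\end{enumerate}
\end{prop}

\begin{proof}
Write the completion of $A\otimes_k\bk$ as $R=T/(f_1,\ldots,f_c)$, where $T$ is a power series ring in $c+2$ variables, $c\geq1$, and the $f_j$ have order at least $2$. Let $I\subset T$ be the preimage of $\fm R$, and put $\Lambda=T/I=\kappa\otimes_k\bk$. Choose variables $w_1,\ldots,w_a,z_1,\ldots,z_e$ such that
$$I=(w)+\fa T,\qquad \fa\subset (z)^2\subset\bk[[z]].$$
Here $a+e=c+2\geq3$, and $e\geq1$ because $\Lambda$ is not reduced.

We shall use three times that a $\Lambda$-module obtained by base change from a $\kappa$-vector space is free.

First, $\Omega_{\Lambda/\bk}$ is free, necessarily with basis $dz_1,\ldots,dz_e$. So $\fa$ is stable under partial derivatives. The leading form of an element of least order in $\fa$ thus has zero partial derivatives, and hence $\fa\subset(z)^p$.

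Second, $\Omega_{A/k}\otimes_A\Lambda$ is free with basis the $dw_i$ and $dz_j$. So each $f_j$ lies in $I$ together with its partial derivatives. This means that
\begin{equation}\label{shape}
f_j\in (w)^2+\fa T\subset (w)^2+(z)^p.
\end{equation}

Put $m=\lfloor p/6\rfloor$. Suppose that $(a,e)\neq(2,1)$. Give each $w_i$ weight $3m$ and each $z_j$ weight $1$. By \eqref{shape} the $f_j$ have weighted order at least $6m$. The number
$$6mc-(3ma+e)=3ma+(6m-1)e-12m$$
increases with $a$ and $e$. In the minimal cases $(a,e)=(3,1),(1,2),(0,3)$ it equals $3m-1$, $3m-2$, $6m-3$. All of these are at least $m-1$, so Lemma \ref{genus} gives (2).

Now let $(a,e)=(2,1)$. There is a single equation, and
$$f\equiv \textstyle\sum h_{ij}(z)w_iw_j \mod (w)^3+\fa T$$
for a symmetric matrix $h=(h_{ij})$ over $\bk[[z]]$. Let $J\subset\fm$ be the Jacobian ideal of $A$ over $k$, so that $JR$ is generated by the partial derivatives of $f$. Then $\Omega_{(A/J)/k}\otimes_A\Lambda$ is the direct sum of $\Lambda\,dz$ and the cokernel of $h$ over $\Lambda$. This is our third free module. Hence $\det h$ is either a unit or zero in $\Lambda$.

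If it is zero, then the image of $h$ is a direct summand of rank at most one. After a linear change of $w_1,w_2$ over $\bk[[z]]$, we get $f\in(w_1^2)+(w)^3+(z^p)$. For the weights $(3m,2m,1)$, the order of $f$ is at least $6m$, and Lemma \ref{genus} again gives (2).

If $\det h$ is a unit, completing the square brings $f$ to the form $w_1w_2+g(z)$ with $g\equiv f(0,0,z)$ modulo $\fa^2$. In particular $g\in\fa$, so $R$ is of type $A_n$ with $n+1\geq p$. If $A$ is regular, then $\fm R$ has two generators and is therefore generated by $w_1,w_2$. In that case $f(0,0,z)$, and hence $g$, generates $\fa$. So $n+1=\dim_{\bk}\Lambda=[\kappa:k]$.
\end{proof}

\section{The minimal resolution}\label{resolution}

Let $\mu:Z\to Y$ be the minimal resolution, and put $\varphi=\pi\circ\mu$. Write $K_Z+\Delta=\mu^*K_Y$, where $\Delta$ is an effective exceptional ${\bf Q}$-divisor, and define
$$D=\Delta+(p-1)\mu^*C.$$
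By Proposition \ref{basechange}, $D$ is an effective divisor with integer coefficients, and
\begin{equation}\label{D}
K_Z+D\sim\varphi^*K_X,\qquad D\geq\Delta+\frac{p-1}{p}\,\varphi^*B.
\end{equation}
The multiplicity in $D$ of any curve that is not $\mu$-exceptional is divisible by $p-1$. Consequently, for every divisor $P$ on $X$,
\begin{equation}\label{congruence}
D\cdot\varphi^*P\equiv0 \pmod{p-1}.
\end{equation}

\begin{lemma}\label{zero}
If $D=0$, then $\bX$ is normal and has at most rational double points.
\end{lemma}

\begin{proof}
We have $B=0$, so $\bX$ is smooth outside a finite set by Lemma \ref{reduced}. It is also Gorenstein, hence normal. So $\bX=Y$, and $\Delta=0$ gives the claim.
\end{proof}

\begin{lemma}\label{rationalcurves}
Every $\mu$-exceptional curve has geometric genus $0$.
\end{lemma}

\begin{proof}
Such a curve $E$ restricts to a divisorial valuation of $F$ centered at a closed point of the regular surface $X$. This valuation is reached by finitely many blow-ups of closed points. So its residue field is $L(u)$ for a finite extension $L$ of $k$. The function field of $E$ is then a finite purely inseparable extension of $\bk(u)$, and hence is rational.
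\end{proof}

\begin{lemma}\label{isotropic}
Assume $p\geq5$. Let $P\not\equiv0$ be a nef divisor on $X$ with $P^2=K_X\cdot P=0$. Then $D\cdot\varphi^*P=K_Z\cdot\varphi^*P=0$.
\end{lemma}

\begin{proof}
Otherwise $K_Z\cdot\varphi^*P<0$ by \eqref{D}. By Riemann--Roch, a multiple of $\varphi^*P$ then has a non-zero moving part. By the Hodge index theorem, this moving part is numerically proportional to $\varphi^*P$. So it defines a fibration whose fiber $\ell$ satisfies $K_Z\cdot\ell=-2$. The $\mu$-exceptional curves and $\varphi^*K_X$ are orthogonal to $\ell$. Thus $D\cdot\ell=2$ is divisible by $p-1$, a contradiction.
\end{proof}

\begin{prop}\label{ruling}
Assume that $p\geq5$, $K_X\equiv0$ and $D\neq0$. Then the following hold.
\begin{enumerate}
\item[$(1)$] $Z$ is rational and has a ${\bf P}^1$-fibration, with general fiber $\ell$.
\item[$(2)$] $D$ has a horizontal component, and all such components are $\mu$-exceptional.
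\item[$(3)$] $\varphi^*B\cdot\ell\leq2$. If equality holds, then $\Delta\cdot\ell\leq2/p$.
\item[$(4)$] $\pi_1(\bX)=1$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $-K_Z\equiv D$, the surface $Z$ has Kodaira dimension $-\infty$. It is not ${\bf P}^2$, since in that case $D=(p-1)C$ would have degree $3$. So there is a ${\bf P}^1$-fibration, and $D\cdot\ell=2<p-1$. This proves (2). By Lemma \ref{rationalcurves} the base curve is rational, which proves (1).

From \eqref{D} we get $\frac{p-1}{p}\,\varphi^*B\cdot\ell\leq 2-\Delta\cdot\ell$, and (3) follows. Finally, $\pi_1(\bX)=\pi_1(Y)$ is a quotient of $\pi_1(Z)=1$.
\end{proof}

\section{Possible configurations of curves}\label{configurations}

\begin{theorem}\label{negative}
Assume that $p\geq13$ and $K_X\equiv0$. Then $B$ is zero, or its components form a negative definite configuration.
\end{theorem}

\begin{proof}
Suppose not. Then $D\neq0$ and Proposition \ref{ruling} applies. In particular $Z$ is rational, so $D\sim-K_Z$. We first show that $B$ contains one of two kinds of configuration, and then exclude each of them.

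\medskip
\noindent
(1) \emph{There is an effective nef divisor $P$ on $X$ of one of the following types.}
\begin{enumerate}
\item[(a)] \emph{$P^2=0$, $\Supp P\subset\Supp B$, and $P$ has a component of multiplicity $1$.}
\item[(b)] \emph{$P^2>0$, $P\leq B$, and $P$ has at most two components.}
\end{enumerate}

If a component of $B$ has non-negative square, take it as $P$. So assume that all components are $(-2)$-curves. Let $R$ and $R'$ be two of them which meet, with $d=d(R)\leq d'=d(R')$. Then $R\cdot R'=jd'$ for an integer $j\geq1$.

If $j\geq2$, then $P=R+R'$ is nef and is of type (a) or (b).

If $j=1$ and $d<d'$, then $d'\geq pd$. Let $b$ be the multiplicity of $R$ in $B$. Lemma \ref{restriction} gives $d'-2bd\leq B\cdot R\leq2d$, so $b\geq2$. The divisor $P=2R+R'$ satisfies $P\cdot R'=0$ and $P\cdot R=d'-4d>0$. It is of type (b).

In the remaining case, $j=1$ and $d=d'$ for all adjacent pairs. On each connected component of $B$, the intersection matrix is then a multiple of that of a configuration of ordinary $(-2)$-curves with a simple dual graph. One of these is not negative definite, so it contains an extended Dynkin diagram $\tilde A_n$, $\tilde D_n$ or $\tilde E_n$ as a full subgraph. The primitive isotropic vector of that diagram is of type (a).

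\medskip
\noindent
(2) \emph{Type {\rm(a)} does not occur.}

Contract $(-1)$-curves orthogonal to $\varphi^*P$ until none is left, and call the result $\nu:Z\to Z_0$. Then $\varphi^*P=\nu^*P_0$ for an effective nef divisor $P_0$. By Lemma \ref{isotropic}, $K_{Z_0}\cdot P_0=0$. No component of $P_0$ is a $(-1)$-curve, so $K_{Z_0}$ has non-negative degree, and hence degree zero, on each of them.

The divisor $D_0=\nu_*D\sim-K_{Z_0}$ is connected, because ${\rm H}^1(Z_0,K_{Z_0})=0$. Its components are orthogonal to $P_0$, and its support contains that of $P_0$ by \eqref{D}. So the two supports agree. It follows that $K_{Z_0}^2=0$. Thus $Z_0$ contains a $(-1)$-curve, and since this curve has intersection number $1$ with $D_0$, the multiplicities of $D_0$ are coprime. Therefore $D_0$ is of Kodaira type, and $P_0$ is a positive integer multiple of $D_0$.

Consider the curve on $Z$ which dominates a component of multiplicity $1$ of $P$. Let $m$ and $a$ be its multiplicities in $\nu^*D_0$ and in $K_Z-\nu^*K_{Z_0}$. Its multiplicity in $D$ is $m-a$. Its multiplicity in $\varphi^*B$ is at least that in $\varphi^*P$, which is at least $m$. The curve is not $\mu$-exceptional, so \eqref{D} gives
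$$m-a\geq p-1,\qquad m-a\geq\frac{p-1}{p}\,m.$$
The second inequality says that $a\leq m/p$. By \eqref{lct} we get $m\leq 6m/p+6$. Hence
$$12\leq p-1\leq m\leq\frac{6p}{p-6}\leq\frac{78}{7},$$
which is absurd.

\medskip
\noindent
(3) \emph{Type {\rm(b)} does not occur if $\varphi^*B\cdot\ell=2$.}

Let $\sigma$ be a horizontal $\mu$-exceptional curve, and put $n=-\sigma^2$. By Proposition \ref{ruling} (3), its coefficient $\delta$ in $\Delta$ is at most $2/p<1/3$. From $(K_Z+\Delta)\cdot\sigma=0$ we get $n-2\leq K_Z\cdot\sigma\leq\delta n$. So $n\leq2$.

It follows that $(2\ell+\sigma)^2\geq2$, while $\varphi^*P\cdot(2\ell+\sigma)\leq4$. The Hodge index theorem gives $(\varphi^*P)^2\leq8$. By \eqref{adjunction},
$$D\cdot\varphi^*P=-K_Z\cdot\varphi^*P\leq10.$$
But $D\cdot\varphi^*P$ is positive by \eqref{D}, and it is divisible by $p-1\geq12$ by \eqref{congruence}. This is a contradiction.

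\medskip
\noindent
(4) \emph{Type {\rm(b)} does not occur if $\varphi^*B\cdot\ell\leq1$.}

As $P$ is big, we have $\varphi^*P\cdot\ell=\varphi^*B\cdot\ell=1$. So $\varphi^*P$ has a unique horizontal component $\sigma$. It is a section, it has multiplicity $1$, and it is $\mu$-exceptional. In particular exactly one component $R$ of $P$ passes through the point $x=\varphi(\sigma)$.

In each fiber, exactly one component is not orthogonal to $\varphi^*P$, and that component has multiplicity $1$. Contracting all the others gives a morphism $\nu:Z\to{\bf F}_n$ to a Hirzebruch surface, with $\varphi^*P=\nu^*P_0$. The section $\sigma_0=\nu(\sigma)$ is orthogonal to the nef and big divisor $P_0$. Hence $\sigma_0^2=-n<0$ and $P_0\sim\sigma_0+n\ell$. By \eqref{congruence},
\begin{equation}\label{cone}
n+2=-K_Z\cdot\varphi^*P\equiv0\pmod{p-1}.
\end{equation}

We claim that $n$ divides twice a power of $p$. The set $W=\Supp\nu^*\sigma_0$ is connected, contains $\sigma$, and consists of curves orthogonal to $\varphi^*P$. A curve on $X$ which meets $P$ and is orthogonal to it must be a component of $P$. Moreover, at most one component of $P$ is orthogonal to $P$. So either $\varphi(W)=\{x\}$, or $\varphi(W)=R$ and $R$ is a $(-2)$-curve with $P\cdot R=0$.

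Let $G$ be the prime divisor on $X$ with $\pi^*G=q\,\mu(\ell)$, where $q$ is a power of $p$. In the two cases put, respectively,
$$G'=2G\qquad\text{or}\qquad G'=2G+\frac{G\cdot R}{d(R)}\,R.$$
This divisor has integer coefficients, and $\varphi^*G'$ is orthogonal to every component of $W$. Apart from $\ell$, all components of $\varphi^*G'$ are orthogonal to $\varphi^*P$, so each is either $\sigma$ or contracted by $\nu$. Therefore $\nu_*\varphi^*G'=2q\ell+c\sigma_0$ for an integer $c$, and
$$0=\varphi^*G'\cdot\nu^*\sigma_0=2q-cn.$$
This proves the claim. Consequently $n+2\equiv3$ or $4$ modulo $p-1$, which contradicts \eqref{cone}.
\end{proof}

\section{Bounds for the characteristic}\label{bounds}

\begin{proof}[Proof of Theorem {\rm\ref{mainNormal} (A)}]
By Lemma \ref{zero}, it suffices to show that $D=0$. If $p\geq5$ and $\pi_1(\bX)\neq1$, this follows from Proposition \ref{ruling} (4).

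Let $p\geq13$ and suppose that $D\neq0$, so that $Z$ is rational. By Theorem \ref{negative}, $h^0(\calO_X(B))=1$. By Lemma \ref{reduced} and its proof, the non-smooth locus of $X$ consists of $B$ and finitely many points. Every component $R$ of $B$ has $d(R)>1$, since $X$ is smooth along any Cartier divisor isomorphic to ${\bf P}^1_k$.

Let $X\to X'$ contract $B$ as in Lemma \ref{contraction}. Then $\bX'=X'\otimes_k\bk$ is a local complete intersection with isolated singularities, so it is normal. Its canonical class is numerically trivial, and $\psi:Z\to\bX'$ is a resolution. Since $Z$ is rational, some singular point of $\bX'$ is not a rational double point.

The point of $X'$ below it has residue field different from $k$. Indeed, this holds for the contracted points by Lemma \ref{contraction}, and a regular point with residue field $k$ is smooth. So Proposition \ref{local} gives $h^0(R^1\psi_*\calO_Z)\geq2$. On the other hand, the Leray spectral sequence gives an exact sequence
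$$0={\rm H}^1(Z,\calO_Z)\to{\rm H}^0(\bX',R^1\psi_*\calO_Z)\to{\rm H}^2(\bX',\calO_{\bX'}).$$
The last space has dimension at most $1$ by Serre duality. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{mainSmooth} (A)}]
Let $X$ be non-smooth. For every entry marked $\times$, and whenever $p\geq13$, Theorem \ref{mainNormal} (A) applies. So $\bX$ has rational double points, and $Z$ is a minimal surface of Kodaira dimension $0$ which contains a $(-2)$-curve. Since $p\geq5$, the classification \cite{BM} shows that $Z$ is a $K3$ or an Enriques surface. In particular $\pi_1(\bX)$, a quotient of $\pi_1(Z)$, is finite. This settles the last row of Table \ref{mainTable}.

For the other rows we have $p\geq11$. By Proposition \ref{local}, each singular point of $\bX$ is of type $A_{q-1}$, where $q>1$ is a power of $p$. The number of exceptional curves is at most $b_2(Z)-1$. If $\pi_1(\bX)\neq1$, then $Z$ is an Enriques surface and $p-1\leq9$, which is impossible. For the same reason $Z$ must be a $K3$ surface, and then $p-1\leq21$, that is, $p\leq19$. If $p\geq13$, there is room for only one singular point, and $q=p$.
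\end{proof}

The same divisor $D$ also deals with the remaining surfaces with nef anticanonical class.

\begin{prop}\label{nef}
Let $X$ be a regular surface such that $-K_X$ is nef and not numerically trivial. If $p\geq5$, then $\bX$ is normal and has at most rational double points. If $p\geq11$, then $X$ is smooth.
\end{prop}

\begin{proof}
Put $N=-\varphi^*K_X$. Then $-K_Z\sim N+D$, so $Z$ has Kodaira dimension $-\infty$. We show that $D=0$.

Suppose that $Z$ is rational. Then $N$ is effective by Riemann--Roch. If $N^2=0$, then $D\cdot N=0$ by Lemma \ref{isotropic}. If $N^2>0$, then $D\cdot N\leq2$ by \eqref{adjunction}, and again $D\cdot N=0$ by \eqref{congruence}. So $\chi(K_Z+N)=1$ and $h^2(K_Z+N)=0$. Hence $-D\sim K_Z+N$ is effective, and $D=0$.

Suppose that $Z$ is ruled over a curve of positive genus, with fiber $\ell$. Since $D\cdot\ell\leq2$, Lemma \ref{rationalcurves} shows that $D$ is vertical. Let $\nu:Z\to Z_0$ be a contraction to a ${\bf P}^1$-bundle. Put $N_0=\nu_*N$, which is nef, and write $\nu_*D\equiv j\ell$ with $j\geq0$. Then $0\geq K_{Z_0}^2=N_0^2+4j$, so $j=N_0^2=0$. As $N^2\geq0$, we get $N=\nu^*N_0$. Thus $D\equiv-(K_Z-\nu^*K_{Z_0})$, and $D=0$.

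Lemma \ref{zero} now gives the first claim. Moreover $K_Z^2=N^2\geq0$, so $b_2(Z)\leq10$. For $p\geq11$, a singular point would give at least $10$ exceptional curves by Proposition \ref{local}. Hence there is none.
\end{proof}

Corollary \ref{fibration} follows by applying these results to the generic fiber of $f$. Its bounds are optimal because the examples in Subsection \ref{K3examples} (for $p=19$) and in Section \ref{eleven} are defined over the function field of a curve, and so spread out to smooth threefolds projective over an open curve.

\section{Construction of non-smooth surfaces}\label{examples}

In this section we prove Theorem \ref{mainSmooth} (B). Let $k_0$ be an algebraically closed field of characteristic $p$. Except in Subsection \ref{char2}, $k$ is the separable closure of $k_0(t)$.

\subsection{Infinite fundamental group}\label{product}

For $p=2,3$, the plane cubic $y^2=x^3+t$ over $k$ is regular and becomes cuspidal over $\bk$. Its product with an elliptic curve is a regular surface $X$ with $K_X\sim0$. Here $\bX$ is not normal and $\pi_1(\bX)$ is infinite.

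\subsection{Quasi-Enriques surfaces in characteristic $2$}\label{char2}

Let $x_0,x_1,x_2,y_0,y_1,y_2$ be coordinates on ${\bf P}^5$. Over the rational function field $k=k_0(a_{ji},b_{ji})$, define $\tilde X$ by
$$\sum_{i=0}^2a_{ji}x_iy_i+\sum_{i=0}^2b_{ji}(x_i+y_i)^2=0\qquad(j=1,2,3).$$
These are three generic members of an ample linear system without base points, so $\tilde X$ is a regular surface. It has $K_{\tilde X}\sim0$. Being a complete intersection, it is geometrically simply connected.

The surface $\tilde X$ meets the subspace $x_0=y_0=0$. At a point of the intersection, the differentials of the three equations lie in the span of $d(x_1y_1)$ and $d(x_2y_2)$. So $\tilde X$ is not smooth.

The involution exchanging $x_i$ and $y_i$ preserves $\tilde X$. On its fixed plane the equations become $\sum_i a_{ji}x_i^2=0$, and these have no solution. So the involution acts freely, and the quotient $X$ is a non-smooth regular surface with $K_X\equiv0$ and $\pi_1(\bX)={\bf Z}/2{\bf Z}$.

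\subsection{Quasi-Enriques surfaces in characteristics $3$, $5$ and $7$}\label{oddEnriques}

Let $J\to{\bf P}^1_k$ be the minimal regular model of one of the elliptic curves $E$ over $k(s)$ in Table \ref{equations}. The last four equations are twisted forms of Delsarte equations with a symmetry of order $p$, of the kind used by Kond\=o \cite{Ko}; see also Matsumoto \cite{M} for $\mu_p$-actions on $K3$ surfaces with rational double points.

\begin{table}[!htb]
\centering
\begin{tabular}{|c|l|l|c|c|}
\hline
$p$ & Equation & Discriminant, up to a constant & $s=0$ & $s=\infty$\\ \hline
$3$ & $y^2=x^3+x^2+s^3-t$ & $s^3-t$ & ${\rm I}_0$ & ${\rm IV}^*$\\ \hline
$5$ & $y^2=x^3+sx+ts^4$ & $s^3(27t^2s^5+4)$ & ${\rm III}$ & ${\rm IV}$\\ \hline
$7$ & $y^2=x^3+s^3x+ts$ & $s^2(4s^7+27t^2)$ & ${\rm II}$ & ${\rm III}$\\ \hline
$11$ & $y^2=x^3+s^7x+ts^5$ & $s^{10}(4s^{11}+27t^2)$ & ${\rm II}^*$ & ${\rm III}$\\ \hline
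$13$ & $y^2=x^3+s^7x+ts^4$ & $s^{8}(4s^{13}+27t^2)$ & ${\rm IV}^*$ & ${\rm III}$\\ \hline
$17$ & $y^2=x^3+s^7x+ts^2$ & $s^{4}(4s^{17}+27t^2)$ & ${\rm IV}$ & ${\rm III}$\\ \hline
$19$ & $y^2=x^3+s^7x+ts$ & $s^{2}(4s^{19}+27t^2)$ & ${\rm II}$ & ${\rm III}$\\ \hline
\end{tabular}
\medskip
\caption{}\label{equations}
\end{table}

At $s=0$ and $s=\infty$, Tate's algorithm requires no inseparable extension of $k$, so $J$ is smooth along these two fibers. The remaining factor of the discriminant is irreducible over $k$, and it is the $p$-th power of a linear form over $\bk$. At this closed point $J$ has a fiber of type ${\rm I}_1$, while $E\otimes\bk(s)$ has reduction of type ${\rm I}_p$.

Hence $\bar J$ has exactly one singular point, of type $A_{p-1}$. Its minimal resolution is a relatively minimal elliptic surface, which is rational for $p\leq7$ and a $K3$ surface for $p\geq11$.

Let $p\leq7$, and choose two points $a,b\in{\bf P}^1(k)$ of good reduction. By Ogg--Shafarevich theory (see \cite[Chapter V]{CD}), there is a class of order $2$ in ${\rm H}^1(\bk(s),E)$ which is locally non-trivial exactly at $a$ and $b$. Its minimal regular model $Z$ is an Enriques surface.

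The extension $\bk(s)/k(s)$ is purely inseparable. So it leaves the absolute Galois group unchanged, and enlarges the group of separable points of $E$ only by $p$-power torsion modulo the old points. Therefore it induces a bijection on the $2$-primary part of ${\rm H}^1(\cdot,E)$, and the same is true over the henselizations. Our class thus descends to $k(s)$, and is locally trivial outside $a$ and $b$.

Let $X$ be the minimal regular model of the descended torsor. Outside $a$ and $b$ it is isomorphic to $J$, \'etale locally on the base. Near $a$ and $b$ it is the quotient of a smooth elliptic fibration over a tame double cover by a free involution, so it is smooth there. Thus $\bX$ has one singular point, of type $A_{p-1}$, and its minimal resolution is $Z$. In particular $K_X\equiv0$ and $\pi_1(\bX)={\bf Z}/2{\bf Z}$.

\subsection{Quasi-$K3$ surfaces}\label{K3examples}

For $p\leq7$, take the \'etale double covers of the surfaces in Subsections \ref{char2} and \ref{oddEnriques}. For $p=11,13,17,19$, take the surfaces $J$ of Table \ref{equations}. This completes the proof of Theorem \ref{mainSmooth}.

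\section{A non-normal surface in characteristic $11$}\label{eleven}

Subsection \ref{product} contains the example with $p=3$ required in Theorem \ref{mainNormal} (B). For $p=11$ we twist a non-normal surface by an infinitesimal group scheme. Wang and Zhang \cite{WZ} obtained their examples for $p\leq7$ in this way, using $\mu_p$-actions whose quotients are $K3$ surfaces with rational double points. We use an $\alpha_{11}$-action whose quotient has an elliptic singularity.

\begin{theorem}
Let $k_0$ be algebraically closed of characteristic $11$, and let $k=k_0(t)$. There is a regular surface $X$ over $k$ with $K_X\sim0$ such that $\bX$ is integral and not normal.
\end{theorem}

\begin{proof}
Let $S\to{\bf P}^1$ be the Weierstrass surface over $k_0$ with the two charts
$$v^2=u^3+s^{11},\qquad v'^2=u'^3+s'\qquad(s'=1/s,\ u'=u/s^4,\ v'=v/s^6).$$
Its dualizing sheaf is trivial, and its only singular point is the origin $o$ of the first chart.

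On ${\bf A}^2=\Spec k_0[x,y]$, consider the vector field
$$\xi=2y\frac{\partial}{\partial x}+3x^2\frac{\partial}{\partial y}.$$
It vanishes only at the origin, and it annihilates $s=y^2-x^3$. It is the invariant vector field of the curve $y^2=x^3+s$, which is supersingular in characteristic $11$. So $\xi^{11}=0$, and $\xi$ defines an action of $\alpha_{11}$. The quotient is the first affine chart $U$ of $S$, via $u=x^{11}$ and $v=y^{11}$.

Over $U\setminus\{o\}$ the quotient map is an $\alpha_{11}$-torsor. Locally it is given by $z^{11}=h$, where $\xi(z)=1$. We have $dz\equiv dx/2y$ modulo $ds$. Transporting this relation by the Frobenius map, and using $d(s^{11})=0$ on $S$, we obtain
$$dh=\eta:=\frac{du}{2v}.$$

We claim that $\eta$ is regular on all of $S\setminus\{o\}$. Along the zero section, $u$ and $v$ are Laurent series in $u/v$ with coefficients in $k_0[s^{11}]$, so $\eta$ is a regular multiple of $d(u/v)$. In the second chart, substituting $s'=v'^2-u'^3$ gives
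$$2\eta=\frac{s'(s'\,du'-4u'\,ds')}{v'}=\frac{s'\bigl((v'^2+11u'^3)\,du'-8u'v'\,dv'\bigr)}{v'}=s'(v'\,du'-8u'\,dv').$$
This proves the claim, and shows that $\eta$ vanishes along the fiber $s=\infty$.

A regular $1$-form on a smooth variety which is exact at the generic point is locally exact, by Cartier's theorem. So the local equations $z^{11}=h$ with $dh=\eta$ extend our torsor to $S\setminus\{o\}$. Gluing it to ${\bf A}^2$, we get an integral surface $V$, finite over $S$, with an action of $\alpha_{11}$. It is smooth above $o$. It is singular along the curve above $s=\infty$, because $dh$ vanishes there.

Let $X$ be the twist of $V\otimes_{k_0}k$ by the $\alpha_{11}$-torsor $\Spec k(t^{1/11})$. Then $X$ is projective, and $\bX\cong V\otimes_{k_0}\bk$ is integral and not normal. Above $o$, the surface $X$ is smooth because $V$ is. Elsewhere it has local equations
$$z^{11}=h+t$$
over $S\otimes_{k_0}k$. These can be solved for $t$, so the local rings of $X$ are local rings of the smooth threefold $(S\setminus\{o\})\times{\bf A}^1$. Hence $X$ is regular.

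The coordinates $z$ are glued by translations. So, by adjunction, $\omega_X$ is the pullback of $\omega_S$ outside the point above $o$. Therefore $K_X\sim0$.
\end{proof}

\end{document}
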